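\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\pts}{\mathcal P}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Few distinct distances implies a heavy line\\ or a lattice of small rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that planar sets with few distinct distances have arithmetic structure. If $n$ points, at most $b$ of them on any line, determine at most $(1/2-\varepsilon)n$ distances, then all but $\varepsilon n$ of them lie in an affine image of $\ZZ^r$, where $r=O_\varepsilon(b^4)$. Moreover, the whole configuration can be realized over a number field whose degree is bounded in terms of $b$ and $\varepsilon$. The constant $1/2$ is best possible. This proves the asymptotic form of Szemer\'edi's conjecture on sets with no three collinear points, except for sets that lie almost entirely in a lattice of bounded rank. That case remains open. We also show that every set of $n$ points with $D$ distances lies, apart from $O(D)$ points, in a lattice of rank $O(\min\{b,\sqrt n\}\,D/n)$.

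The proofs apply $\QQ$-linear maps to the squared distances, and then combine a trace inequality with a count of isosceles triangles.
\end{abstract}

\section{Introduction}

For a finite set $\pts\subset\RR^2$, write $D(\pts)$ for the number of distinct distances between its points. Erd\H os \cite{erd46} observed that a square grid of $n$ points has $O(n/\sqrt{\log n})$ distances, and Guth and Katz \cite{GK} proved that every set of $n$ points has $\Omega(n/\log n)$. Erd\H os \cite{erd86} also conjectured that sets with as few distances as the grid have lattice structure, and asked whether they must at least have many points on a line.

Much less is known about these structural questions (see \cite{BRW} for a recent discussion). Sheffer, Zahl, and De Zeeuw \cite{SZZ} showed that if $D(\pts)=o(n)$, then every line has $o(n^{7/8})$ points of $\pts$ and every circle has $o(n^{5/6})$. Raz, Roche-Newton, and Sharir \cite{RRS} lowered the first exponent, other curves were treated by Pach and De Zeeuw \cite{PdZ}, and Lund, Sheffer, and De Zeeuw \cite{LSZ} studied the number of rich lines. Additive structure has been obtained under extra hypotheses, by Hanson \cite{Han} for Cartesian products and by Mansfield and Passant \cite{MP} for sets with few triangles.

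A closely related problem concerns sets without heavy lines. By counting isosceles triangles, Szemer\'edi showed that $D(\pts)\ge (n-1)/(b+1)$ when no line has more than $b$ points of $\pts$ (see \cite{erd75}). For $b=2$ he conjectured that the regular polygon is optimal.

\begin{conjecture}[Szemer\'edi]\label{con:sz}
A set of $n$ points in $\RR^2$ with no three on a line determines at least $\lfloor n/2\rfloor$ distinct distances.
\end{conjecture}

The lower bound $(n-1)/3$ was only recently refined \cite{AB}, and then improved by a linear term \cite{Lin}.

In this paper we connect the two problems. Define the \emph{rank} $\rk(A)$ of a finite set $A\subset\RR^2$ to be the dimension of the $\QQ$-vector space spanned by the differences of its points. Equivalently, it is the least $r$ such that $A$ lies in a set of the form $p+\ZZ v_1+\cdots+\ZZ v_r$, which we call a \emph{lattice of rank $r$}. Such a lattice need not be discrete. A grid has rank $2$, while $n$ generic points have rank $n-1$. Our first theorem says that a set without heavy lines can beat the regular polygon by a constant factor only if it lies mostly in a lattice of small rank.

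\begin{theorem}\label{th:half}
Let $0<\varepsilon<1/2$, and let $\pts$ be a set of $n$ points in $\RR^2$ with at most $b$ on any line. If $D(\pts)\le(1/2-\varepsilon)n$, then some subset of at least $(1-\varepsilon)n$ points of $\pts$ has rank $O(b^4/\varepsilon^{20})$.
\end{theorem}

The constant $1/2$ cannot be increased. For an odd prime $n$, the regular $n$-gon has $b=2$ and $(n-1)/2$ distances, and any $k$ of its vertices have rank $k-1$.

The following consequence applies to the whole set, with no exceptional points.

\begin{corollary}\label{co:field}
Let $\pts$ be as in Theorem \ref{th:half}. Then the points of $\pts$ can be moved by an arbitrarily small amount, without changing which distances are equal or which triples are collinear, so that all their coordinates lie in one number field of degree $O_{b,\varepsilon}(1)$.
\end{corollary}

Thus the asymptotic form $D(\pts)\ge(1/2-o(1))n$ of Conjecture \ref{con:sz} is equivalent to its restriction to number fields of bounded degree. This contrasts with the unit distance conjecture, which was disproved in \cite{OAI} using points of bounded height in number fields of growing degree. The next corollary rules out such a counterexample here.

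\begin{corollary}\label{co:height}
Let $b$ be fixed, and let $\pts$ be a set of $n$ points with at most $b$ on any line. If the coordinates of these points are algebraic numbers, of any degree, with absolute logarithmic height $o(\log n)$, then $D(\pts)\ge(1/2-o(1))n$.
\end{corollary}

Theorem \ref{th:half} says nothing when $b\ge n^{1/4}$, and sets with as few distances as the grid are expected to have about $\sqrt n$ collinear points. Our second theorem covers every $b$, and it only uses the distances from one point at a time.

\begin{theorem}\label{th:all}
Let $\pts$ be a set of $n\ge2$ points in $\RR^2$ with at most $b$ on any line. Suppose that each point of $\pts$ has at most $D$ distinct distances to the other points. Then $O(D)$ points can be removed from $\pts$ so that the remaining set has rank
\[ O\left(\min\{b,\sqrt n\}\cdot D/n\right). \]
\end{theorem}

In particular, if $D(\pts)=o(n)$, then all but $o(n)$ points of $\pts$ lie in a lattice of rank $o(\sqrt n)$. For each $\alpha>0$, either $\pts$ has $n^\alpha$ collinear points or this rank is $o(n^\alpha)$. We know of no earlier bound on the rank of a general planar set in terms of its number of Euclidean distances.

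These results fall short of the conjectures that motivate them. We do not settle Conjecture \ref{con:sz} in lattices of bounded rank, and the rank in Theorem \ref{th:all} is far above the constant that Erd\H os's conjecture suggests.

The idea behind both proofs is as follows. Suppose that the squared distances span a $\QQ$-vector space of dimension $u$. A point is an affine function of two differences of squared distances, so $\rk(\pts)\le 2u$. We show in the other direction that, roughly, $u\le (D(\pts)/n)\rk(\pts)$, up to an error of order $\sqrt{u}$ when $b$ is fixed. For $D(\pts)\le(1/2-\varepsilon)n$ the two inequalities are compatible only if the rank is small. The second inequality is a trace estimate. Its main term counts the distances, and its error term is controlled by Szemer\'edi's count of isosceles triangles.

The scheme of rescaling a matrix and then comparing its trace with its off-diagonal entries comes from the rank bounds for design matrices of Barak, Dvir, Wigderson, and Yehudayoff \cite{BDWY}. The rescaling that we use is a variant of one due to Barthe \cite{Bar} and Forster \cite{For}, which was applied to related problems in \cite{DSW}. Dimension over $\QQ$ also plays a central role in the work of Alon, Buci\'c, and Sauermann \cite{ABS} on distances in typical norms. Our treatment of the quadratic term in Section \ref{sec:half} is related to the fact that points which all see the same distances lie near a circle; see \cite{PS,PTS}.

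Section \ref{sec:prelims} collects the linear algebra. Section \ref{sec:half} contains the proofs of Theorem \ref{th:half} and its corollaries, and Section \ref{sec:all} contains the proof of Theorem \ref{th:all}.

\section{Preliminaries}\label{sec:prelims}

For points $p=(p_x,p_y)$ and $q=(q_x,q_y)$, let $d(p,q)$ be the \emph{square} of the distance between them. We call a map $\varphi\colon\RR\to\RR$ \emph{additive} if it is $\QQ$-linear. Such a map can be prescribed freely on any $\QQ$-independent set. Hence, for real numbers $s_1,\dots,s_k$, the vectors $(\varphi(s_1),\dots,\varphi(s_k))$ form a real subspace of $\RR^k$ whose dimension equals that of the $\QQ$-span of $s_1,\dots,s_k$.

For a finite set $A\subset\RR^2$ and a point $p\in\RR^2$, we define three real vector spaces of functions on $A$:
\begin{align*}
V(A)&=\{\,q\mapsto c+\varphi_1(q_x)+\varphi_2(q_y)\,\},\\
E(A)&=\{\,q\mapsto c+\varphi_1(q_x)+\varphi_2(q_y)+\varphi_3(q_x^2+q_y^2)\,\},\\
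E_p(A)&=\{\,q\mapsto c+\varphi(d(p,q))\,\}.
\end{align*}
Here $c$ ranges over $\RR$, and $\varphi,\varphi_i$ range over the additive maps. If $A\ne\emptyset$, then $\dim V(A)=\rk(A)+1$. For $A'\subset A$, restriction maps each of these spaces onto the corresponding space for $A'$.

\begin{lemma}\label{le:pins}
Let $A\subset\RR^2$ be finite.
\begin{enumerate}
\item[(a)] For all points $p,p'$ we have $E_p(A)\subset E(A)$, and for additive $\varphi$ the function $q\mapsto\varphi(d(p,q))-\varphi(d(p',q))$ lies in $V(A)$.
\item[(b)] If $p_1,p_2,p_3$ are not collinear, then $E(A)=E_{p_1}(A)+E_{p_2}(A)+E_{p_3}(A)$.
\item[(c)] If, in addition, all $d(p_i,q)$ with $q\in A$ lie in a $\QQ$-vector space of dimension $u$, then $\dim V(A)\le 2u+1$ and $\dim E(A)\le 3u+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\varphi$ is additive and $c\in\RR$, then $s\mapsto\varphi(cs)$ is additive. Part (a) now follows from
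\[ d(p,q)=(p_x^2+p_y^2)-2p_xq_x-2p_yq_y+(q_x^2+q_y^2). \]
Since $p_1,p_2,p_3$ are not collinear, $q_x$ and $q_y$ are affine functions, with real coefficients, of the two quantities $d(p_i,q)-d(p_3,q)$, $i=1,2$. Therefore every member of $V(A)$ has the form
\[ c+\varphi_1\big(d(p_1,q)-d(p_3,q)\big)+\varphi_2\big(d(p_2,q)-d(p_3,q)\big). \]
Also, $q_x^2+q_y^2$ is an affine function of these two quantities and $d(p_3,q)$. This proves (b) and (c).
\end{proof}

The next lemma is Szemer\'edi's count.

\begin{lemma}\label{le:iso}
Let $A$ be a set of $N$ points with at most $b$ on any line, and let $k(p,r)$ be the number of $q\in A$ with $d(p,q)=r$. Then
\[ \sum_{p\in A}\sum_{r>0}k(p,r)^2\le(b+1)N^2. \]
\end{lemma}

\begin{proof}
The sum counts triples $(p,q,q')$ with $d(p,q)=d(p,q')>0$. At most $N^2$ of them have $q=q'$. If $q\ne q'$, then $p$ lies on their perpendicular bisector, which leaves at most $b$ choices.
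\end{proof}

We will bound dimensions by traces.

\begin{lemma}\label{le:trace}
Let $e_1,\dots,e_k$ be orthonormal vectors in a Euclidean space, and let $W$ be a subspace of their span. If $M$ is positive semidefinite and $\langle f,Mf\rangle\ge\|f\|^2$ for all $f\in W$, then $\dim W\le\sum_i\langle e_i,Me_i\rangle$.
\end{lemma}

\begin{proof}
The sum is the same for every orthonormal basis of the span. Choose one that extends an orthonormal basis of $W$.
\end{proof}

Recall that the matrix $\Pi$ of an orthogonal projection in $\RR^Y$ satisfies
\begin{equation}\label{eq:HS}
\sum_{q,q'\in Y}\Pi(q,q')^2=\operatorname{rank}\Pi
\qquad\text{and}\qquad
\Pi(q,q')^2\le\Pi(q,q)\,\Pi(q',q').
\end{equation}
The following variant of the Barthe--Forster lemma \cite{Bar,For} makes all the diagonal entries small. For a subspace $W\subset\RR^Y$ and a set $S\subset Y$, let $W[S]$ be the space of functions in $W$ that vanish outside $S$. For a positive function $a$ on $Y$, put $\sqrt a\,W=\{\sqrt a\, f: f\in W\}$.

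\begin{lemma}\label{le:scale}
Let $Y$ be a finite set, let $W_1,\dots,W_k$ be subspaces of $\RR^Y$, and let $t,\theta_1,\dots,\theta_k>0$. Suppose that
\[ \sum_i\theta_i\dim W_i[S]<t|S| \]
for every nonempty $S\subset Y$. Then there is a positive function $a$ on $Y$ such that the orthogonal projections $\Pi_i$ onto $\sqrt a\,W_i$ satisfy $\sum_i\theta_i\Pi_i(q,q)\le t$ for all $q\in Y$.
\end{lemma}

\begin{proof}
We may assume that no $W_i$ is zero. Fix a basis of $W_i$, and let $v_{i,q}$ be the column vector of the values of the basis functions at $q$. For $\tau\in[0,\infty)^Y$, set
\[ M_i(\tau)=\sum_{q\in Y}e^{-\tau_q}v_{i,q}v_{i,q}^T,\qquad
G(\tau)=\sum_i\theta_i\log\det M_i(\tau)+t\sum_{q\in Y}\tau_q. \]
With $a(q)=e^{-\tau_q}$ we have $\Pi_i(q,q)=a(q)\,v_{i,q}^TM_i(\tau)^{-1}v_{i,q}$, and so
\[ \partial G/\partial\tau_q=t-\sum_i\theta_i\Pi_i(q,q). \]
At a minimum of $G$ on $[0,\infty)^Y$ these derivatives are nonnegative. It therefore suffices to show that a minimum exists.

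Put $S_s=\{q:\tau_q>s\}$. Go through $Y$ in order of increasing $\tau_q$, and greedily select a set $I_i$ for which $\{v_{i,q}:q\in I_i\}$ is a basis. Then $|I_i\setminus S_s|$ is the dimension of the span of $\{v_{i,q}:q\notin S_s\}$, so $|I_i\cap S_s|=\dim W_i[S_s]$. The Cauchy--Binet formula gives
\[ \log\det M_i(\tau)\ge-C-\sum_{q\in I_i}\tau_q=-C-\int_0^\infty\dim W_i[S_s]\,ds, \]
with $C$ independent of $\tau$. Consequently,
\[ G(\tau)\ge-C'+\int_0^\infty\Big(t|S_s|-\sum_i\theta_i\dim W_i[S_s]\Big)ds\ge-C'+c\max_q\tau_q, \]
with $C'$ and $c>0$ independent of $\tau$. Hence $G$ attains its minimum.
\end{proof}

\section{The proof of Theorem \ref{th:half}}\label{sec:half}

Put $D=D(\pts)$ and $\theta=\varepsilon/10$. For $A\subset\pts$, define
\[ \psi(A)=\dim V(A)+\theta\dim E(A), \]
and let $\psi_0=(7b)^4\theta^{-20}$. We will repeatedly remove a few points so as to lower $\psi$ by a constant factor.

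\begin{lemma}\label{le:step}
Let $A\subset\pts$ satisfy $|A|\ge(1-\varepsilon)n$ and $\psi(A)\ge\psi_0$. Then there is a set $A'\subset A$ with
\[ \psi(A')\le(1-4\theta)\psi(A)\qquad\text{and}\qquad |A\setminus A'|\le 70\,b\,\theta^{-3}\psi(A)^{-1/4}\,n. \]
\end{lemma}

\begin{proof}
Write $N=|A|$ and $\psi=\psi(A)$. Since $1-2\varepsilon\le(1-\varepsilon)^2$, we have
\begin{equation}\label{eq:D}
D\le(1-10\theta)N/2.
\end{equation}

\emph{Choosing weights.}
Let $t=(1+\theta)\psi/N$. Among the sets $Y\subset A$ that minimize $\psi(Y)-t|Y|$, choose one of the smallest size. Comparing $Y$ with $A$ gives $-t|Y|\le\psi-tN=-\theta\psi$, so
\begin{equation}\label{eq:Y}
|Y|\ge\theta N/2.
\end{equation}
Comparing $Y$ with $Y\setminus S$, for nonempty $S\subset Y$, gives
\[ \dim V(Y)[S]+\theta\dim E(Y)[S]=\psi(Y)-\psi(Y\setminus S)<t|S|. \]
By Lemma \ref{le:scale}, there is a positive function $a$ on $Y$ such that the orthogonal projections $\Pi_V$ and $\Pi_E$ onto $\sqrt a\,V(Y)$ and $\sqrt a\,E(Y)$ satisfy
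\begin{equation}\label{eq:diag}
\Pi_V(q,q)+\theta\,\Pi_E(q,q)\le t\qquad(q\in Y).
\end{equation}
Both projections have rank at most $\psi/\theta$.

Let $m=\lfloor\theta^{3/2}\sqrt\psi/(4b)\rfloor$. Since $\psi\ge\psi_0$, we have $m\ge1/\theta$. With $Y$ and $a$ fixed, choose $p_1,\dots,p_m\in A$ independently and uniformly at random. Let $U$ be the $\QQ$-span of the numbers $d(p_i,q)$, for $1\le i\le m$ and $q\in Y$, and let $u=\dim_\QQ U$. We show that, with positive probability, $u$ is noticeably less than $\psi/2$ while $U$ contains $d(p,q)$ for most pairs $(p,q)\in A\times Y$.

\medskip
\emph{An upper bound for $u$.}
We work in the Euclidean space of real matrices with rows indexed by $1,\dots,m$ and columns indexed by $Y$. For additive $\varphi$, let
\[ f_\varphi(i,q)=\sqrt{a(q)}\,\varphi(d(p_i,q)). \]
These matrices form a subspace of dimension $u$. For each $r>0$ that occurs among the $d(p_i,q)$, let $e_r$ be the unit vector proportional to $\sqrt{a(q)}\,\mathbf 1[d(p_i,q)=r]$. There are at most $D$ vectors $e_r$. They are orthonormal, and their span contains every $f_\varphi$, because $\varphi(0)=0$.

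Consider the symmetric matrix
\[ M\big((i,q),(i',q')\big)=\mathbf 1[i=i']\,\Pi_V(q,q')+\frac1m\Pi_E(q,q'). \]
If $f$ has rows $f_1,\dots,f_m$ with mean $\bar f$, then
\[ \langle f,Mf\rangle=\sum_i\|\Pi_Vf_i\|^2+m\|\Pi_E\bar f\|^2
\ge\sum_i\|\Pi_V(f_i-\bar f)\|^2+m\|\Pi_E\bar f\|^2. \]
In particular, $M$ is positive semidefinite. For $f=f_\varphi$, Lemma \ref{le:pins}(a) shows that $f_i-\bar f\in\sqrt a\,V(Y)$ and $\bar f\in\sqrt a\,E(Y)$, so the right-hand side equals $\|f\|^2$. Lemma \ref{le:trace} now gives $u\le\sum_r\langle e_r,Me_r\rangle$. The diagonal entries of $M$ are at most $t$, by \eqref{eq:diag} and $m\ge1/\theta$, and the entries of $e_r$ lie in $[0,1]$. Hence
\begin{equation}\label{eq:u}
u\le Dt+\sum\big|M\big((i,q),(i',q')\big)\big|,
\end{equation}
where the sum is over all $(i,q)\ne(i',q')$ with $d(p_i,q)=d(p_{i'},q')>0$.

We bound the expectation of this sum. A term with $i=i'$ requires $p_i$ to lie on the bisector of $q$ and $q'$, which has probability at most $b/N$. By \eqref{eq:HS} and the Cauchy--Schwarz inequality, these terms contribute at most
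\[ m\cdot\frac bN\sum_{q,q'}\big(|\Pi_V(q,q')|+|\Pi_E(q,q')|\big)\le2mb\sqrt{\psi/\theta}. \]
Now let $i\ne i'$. With $k(q,r)$ as in Lemma \ref{le:iso}, put $\kappa(q)=\sum_{r>0}k(q,r)^2$. Since $p_i$ and $p_{i'}$ are independent, the term is present with probability
\[ N^{-2}\sum_{r>0}k(q,r)k(q',r)\le N^{-2}\sqrt{\kappa(q)\kappa(q')}. \]
Using Cauchy--Schwarz, \eqref{eq:HS}, and Lemma \ref{le:iso}, we see that these terms contribute at most
\[ \frac m{N^2}\sum_{q,q'}|\Pi_E(q,q')|\sqrt{\kappa(q)\kappa(q')}
\le\frac m{N^2}\sqrt{\psi/\theta}\,\sum_q\kappa(q)\le m(b+1)\sqrt{\psi/\theta}. \]
The two contributions add up to at most $4mb\sqrt{\psi/\theta}\le\theta\psi$. By \eqref{eq:D} and \eqref{eq:u}, the expectation of $u$ is at most
\[ (1-10\theta)(1+\theta)\psi/2+\theta\psi\le(1-7\theta)\psi/2. \]
Since $(1-7\theta)/(1-6\theta)\le1-\theta$, Markov's inequality shows that with probability at least $\theta$ we have
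\begin{equation}\label{eq:usmall}
u\le(1-6\theta)\psi/2.
\end{equation}

\emph{Most squared distances lie in $U$.}
Call a pair $(p,q)\in A\times Y$ \emph{missed} if $d(p,q)\notin U$. For $r>0$, let $n_r$ be the number of $p\in A$ that have $d(p,q)=r$ for some $q\in Y$, and let $s_r=\sum_{p\in A}k(p,r)^2$. At most $\sqrt{n_rs_r}$ pairs in $A\times Y$ have squared distance $r$, and the probability that $r\notin U$ is at most $e^{-mn_r/N}$. Since $\sqrt x\,e^{-x}\le1$ for $x\ge0$, the expected number of missed pairs is at most
\[ \sum_{r>0}\sqrt{n_rs_r}\,e^{-mn_r/N}\le\sqrt{\frac Nm}\sum_{r>0}\sqrt{s_r}
\le\sqrt{\frac Nm}\sqrt{D(b+1)N^2}\le N^2\sqrt{\frac bm}. \]
Here we used Lemma \ref{le:iso} and $D\le N/2$. The number of missed pairs exceeds $2/\theta$ times this bound with probability at most $\theta/2$. We may therefore fix $p_1,\dots,p_m$ so that \eqref{eq:usmall} holds and at most $2\theta^{-1}N^2\sqrt{b/m}$ pairs are missed.

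By \eqref{eq:Y}, at least half of the points $q\in Y$ are the second member of at most $8\theta^{-2}N\sqrt{b/m}$ missed pairs. Since $\psi\le2N$, we have $|Y|/2\ge\theta\psi_0/8>b$, so three of these points, say $q_1,q_2,q_3$, are not collinear. Let $A'$ be the set of $p\in A$ such that $d(p,q_j)\in U$ for $j=1,2,3$. Using $m\ge\theta^{3/2}\sqrt\psi/(8b)$, we get
\[ |A\setminus A'|\le24\,\theta^{-2}N\sqrt{b/m}\le70\,b\,\theta^{-3}\psi^{-1/4}n. \]
Finally, Lemma \ref{le:pins}(c), applied to $A'$ and $q_1,q_2,q_3$, together with \eqref{eq:usmall}, gives
\[ \psi(A')\le(2+3\theta)u+2\le(1-9\theta/2)\psi+2\le(1-4\theta)\psi. \qedhere\]
\end{proof}

We now start with $A_0=\pts$, and apply Lemma \ref{le:step} to obtain $A_{j+1}$ from $A_j$ as long as $\psi(A_j)\ge\psi_0$. Suppose that it has been applied to $A_0,\dots,A_j$. Then $\psi(A_{j-i})\ge(1-4\theta)^{-i}\psi_0$ for $0\le i\le j$. Since $(1-4\theta)^{1/4}\le1-\theta$, the number of points removed so far is at most
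\[ 70\,b\,\theta^{-3}\psi_0^{-1/4}n\sum_{i\ge0}(1-\theta)^i=10\theta n=\varepsilon n. \]
So the size hypothesis of the lemma always holds. The process ends with a set of at least $(1-\varepsilon)n$ points whose rank is less than $\psi_0=O(b^4/\varepsilon^{20})$. This proves Theorem \ref{th:half}. \qed

\begin{proof}[Proof of Corollary \ref{co:field}]
Let $\pts'$ be the subset given by Theorem \ref{th:half}, and let $R=O_{b,\varepsilon}(1)$ be its rank. Choose $R+1$ points of $\pts'$ such that every point of $\pts'$ is a rational affine combination of them, and let $\pi_0\in\RR^{2R+2}$ be the vector of their coordinates. We have $|\pts'|>2D(\pts)$, so each $p\in\pts\setminus\pts'$ is equidistant from three points of $\pts'$. These three points are not collinear, and $p$ is their circumcenter. Thus the coordinates of all points of $\pts$ are the values at $\pi_0$ of rational functions of degree $O(1)$ with rational coefficients. These functions define a labelled configuration $\pts(\pi)$ for every $\pi$ near $\pi_0$.

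After clearing denominators, each equality of distances and each collinear triple in $\pts$ becomes a polynomial equation in $\pi$, of degree $O(1)$ and with rational coefficients. The sum of the squares of these polynomials defines a real algebraic set $Z$ that contains $\pi_0$. Take a rational point $\pi_1$ close to $\pi_0$, and let $\pi$ be the lexicographically first of the points of $Z$ nearest to $\pi_1$. Then $\|\pi-\pi_0\|\le2\|\pi_1-\pi_0\|$. Each coordinate of $\pi$ is the unique solution of a first-order formula over the reals, with rational coefficients and of complexity $O_R(1)$. By the Tarski--Seidenberg theorem, it is a root of a nonzero rational polynomial of degree $O_R(1)$.

Hence $\pts(\pi)$ has coordinates in a number field of degree $O_R(1)$, and it satisfies all the equations that $\pts$ does. If $\pi_1$ is close enough to $\pi_0$, then by continuity the points remain distinct, and no new equal distances or collinear triples appear.
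\end{proof}

\begin{proof}[Proof of Corollary \ref{co:height}]
Fix $0<\varepsilon<1/2$. Suppose that $D(\pts)\le(1/2-\varepsilon)n$ and that all coordinates have height at most $H$, where $H\ge1$. Let $\pts'$ and $R$ be as above, identify $\RR^2$ with $\CC$, and fix $p_0\in\pts'$. Choose a basis $\beta_1,\dots,\beta_R$ of the $\QQ$-span of $\pts'-p_0$ from among the elements of that set. There are embeddings $\sigma_1,\dots,\sigma_R$ of the field $\QQ(\beta_1,\dots,\beta_R)$ into $\CC$ with $\det(\sigma_i\beta_j)\ne0$.

Write each $p\in\pts'$ as $p_0+\sum_jc_j\beta_j$ with $c_j\in\QQ$. Cramer's rule expresses $c_j$ as a quotient of two $R\times R$ determinants whose entries have height $O(H)$. So $c_j$ has height $O_R(H)$. There are only $e^{O_R(H)}$ such rational vectors $(c_1,\dots,c_R)$, while $|\pts'|\ge n/2$. Therefore $H=\Omega_{b,\varepsilon}(\log n)$, which contradicts the hypothesis when $n$ is large.
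\end{proof}

\noindent{\bf Remark.} The factor $1/m$ in the definition of $M$ is what produces the sharp constant. The term $q_x^2+q_y^2$ is the same for all the points $p_i$, so its contribution to the trace is negligible. With a single point $p_i$, the space $E$ would take the place of $V$, and the threshold would drop from $1/2$ to $1/3$.

\section{The proof of Theorem \ref{th:all}}\label{sec:all}

If a line contains at least $n/2$ points of $\pts$, then $D\ge n/2-1$ and we may remove every point. So we assume that there is no such line.

Let $B=\min\{b,2\sqrt n\}$. Call a line \emph{heavy} if it has more than $B$ points of $\pts$, and let $h(p)$ be the number of heavy lines through $p$. We claim that
\begin{equation}\label{eq:heavy}
\sum_{p\in\pts}h(p)\le3n/2.
\end{equation}
If $B=b$, there are no heavy lines. Otherwise, any $L$ heavy lines have more than $2L\sqrt n$ incidences with $\pts$, and at most $n+\binom L2$. These bounds are incompatible for $L=\lceil\sqrt n\rceil$. So there are fewer than $\sqrt n$ heavy lines, and \eqref{eq:heavy} follows from the upper bound.

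We split $\pts$ into layers to which Lemma \ref{le:scale} applies. Put $t_j=2^j/n$ and $Y_0=\emptyset$. For $j\ge1$, let $Y_j$ minimize $\dim E(Y)-t_j|Y|$ over all $Y$ with $Y_{j-1}\subset Y\subset\pts$, and have the smallest size among the minimizers. Adding a point raises $\dim E$ by at most one, so $Y_j=\pts$ once $t_j>1$. Write $Z_j=Y_j\setminus Y_{j-1}$ and $F_j=\dim E(Y_j)$. Then
\begin{equation}\label{eq:layer}
t_{j-1}|Z_j|\le F_j-F_{j-1}\le F_j.
\end{equation}
For $j\ge2$ this follows by comparing $Y_j$ with the minimizer $Y_{j-1}$. For $j=1$ it holds because $E(Y_1)$ contains the constants.

Let $W_j\subset\RR^{Z_j}$ consist of the restrictions to $Z_j$ of the functions in $E(Y_j)$ that vanish on $Y_{j-1}$. Its dimension is $F_j-F_{j-1}$. For nonempty $S\subset Z_j$, the choice of $Y_j$ gives
\[ \dim W_j[S]=F_j-\dim E(Y_j\setminus S)<t_j|S|. \]
By Lemma \ref{le:scale}, there is a positive function $a$ on $\pts$ such that, for each $j$, the orthogonal projection $\Pi_j$ onto $\sqrt a\,W_j$ has diagonal entries at most $t_j$. By \eqref{eq:HS}, all its entries have absolute value at most $t_j$.

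Each $p\in\pts$ partitions $\pts$, according to the distance from $p$, into at most $D+1\le2D$ classes. If a class meets $Z_j$ but not $Y_{j-1}$, we call its intersection with $Z_j$ a \emph{$(p,j)$-piece}. Let $c_j(p)$ be the number of $(p,j)$-pieces, and set
\[ \nu_j=\frac1n\sum_{p\in\pts}(1+h(p))\,c_j(p). \]
Each class gives exactly one piece. So $\sum_jc_j(p)\le2D$, and \eqref{eq:heavy} implies $\sum_j\nu_j\le5D$.

\begin{lemma}\label{le:layers}
For every $j\ge1$,
\[ \frac1n\sum_{p\in\pts}\dim E_p(Y_j)\le\sum_{i=1}^jt_i\nu_i+\sqrt{2BDF_j/n}. \]
\end{lemma}

\begin{proof}
The functions in $E_p(Y_i)$ that vanish on $Y_{i-1}$ form a space of dimension $\dim E_p(Y_i)-\dim E_p(Y_{i-1})$. On $Z_i$, such a function lies in $W_i$. It is also a linear combination of the indicator functions of the $(p,i)$-pieces, because it is constant on each class. For $q$ in a $(p,i)$-piece $S$, put $\mu_p(q)=a(q)/\sum_{q'\in S}a(q')$. After multiplying the functions by $\sqrt a$, we apply Lemma \ref{le:trace} with $M=\Pi_i$ and the orthonormal vectors $\sqrt{\mu_p}\,\mathbf 1_S$. This gives
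\begin{equation}\label{eq:piece}
\dim E_p(Y_i)-\dim E_p(Y_{i-1})\le\sum_S\sum_{q,q'\in S}\sqrt{\mu_p(q)\mu_p(q')}\;\Pi_i(q,q'),
\end{equation}
where $S$ runs over the $(p,i)$-pieces.

In each piece, the terms with $q=q'$ contribute at most $t_i$. For $q\ne q'$, the bisector of $q$ and $q'$ passes through $p$. Among the ordered pairs with a given bisector, each point occurs at most once as $q$ and at most once as $q'$. By Cauchy--Schwarz, these pairs also contribute at most $t_i$. Thus the terms of \eqref{eq:piece} in which $q=q'$ or the bisector is heavy add up to at most $t_i(1+h(p))c_i(p)$. Their average over $p$ is at most $t_i\nu_i$.

The average of the remaining terms is $\sum T_i(q,q')\Pi_i(q,q')$. Here the sum is over distinct $q,q'\in Z_i$ whose bisector is not heavy, and
\[ T_i(q,q')=\frac1n\sum_p\sqrt{\mu_p(q)\mu_p(q')}, \]
with $p$ running over the points for which $q$ and $q'$ lie in a common $(p,i)$-piece. There are at most $B$ such points, so $T_i(q,q')^2\le Bn^{-2}\sum_p\mu_p(q)\mu_p(q')$. Since $\mu_p$ has total mass one on each piece,
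\[ \sum_i\sum_{q,q'}T_i(q,q')^2\le\frac B{n^2}\sum_{p\in\pts}\sum_ic_i(p)\le\frac{2BD}n. \]
By \eqref{eq:HS}, we also have $\sum_{i\le j}\sum_{q,q'}\Pi_i(q,q')^2\le F_j$. We sum \eqref{eq:piece} over $i\le j$, average over $p$, and apply Cauchy--Schwarz to obtain the lemma.
\end{proof}

For at least $n/2$ points $p$, the dimension of $E_p(Y_j)$ is at most twice its average. Three of these points are not collinear. Lemmas \ref{le:pins}(b) and \ref{le:layers} therefore give
\[ F_j\le6\sum_{i=1}^jt_i\nu_i+6\sqrt{2BDF_j/n}. \]
Let $R=288BD/n$. If $F_j>R$, then the last term is less than $F_j/2$, so $F_j\le12\sum_{i\le j}t_i\nu_i$. By \eqref{eq:layer}, for such $j$ we have
\[ |Z_j|\le24\sum_{i=1}^j2^{i-j}\nu_i. \]
Summing, we find that the layers with $F_j>R$ contain at most $48\sum_i\nu_i\le240D$ points in total. Since $F_j$ is nondecreasing, the other points form a set $Y_j$ with $F_j\le R$. Its rank is at most $R$, which completes the proof of Theorem \ref{th:all}. \qed

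\medskip
\noindent{\bf Remarks.} If $D<n/240$, then the remaining set is not empty, so $R\ge1$. This recovers Szemer\'edi's bound $b=\Omega(n/D)$, and the proof shows that his bound improves in proportion to the rank of the remaining set. The factor $\sqrt n$ enters only through the estimate for $T_i$, where we allowed every bisector that is not heavy to have $B$ points. A better treatment of these bisectors would lower the rank for sets with as few distances as the grid.

\end{document}
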